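# The optimal dependence on treewidth for every counting CSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite set Γ of constraint functions with complex algebraic values on a finite domain, we define a computable integer q(Γ). We solve #CSP(Γ) in time $q(\Gamma)^t n^{O(1)}$ on instances given with a tree decomposition of width t. Conversely, every unweighted counting CSP on a domain of size q(Γ) reduces to #CSP(Γ) with only an additive constant increase in width. So the base is optimal under the treewidth SETH. For counting homomorphisms to a fixed graph, without lists, we give the optimal base explicitly.

## 1. Introduction

Fix a finite domain D with $|D|\ge2$ and a finite set Γ of functions $D^r\to\overline{\mathbb Q}$ of arbitrary arities. An instance of #CSP(Γ) applies functions from Γ to tuples of variables. The task is to sum the product of these constraints over all assignments.

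The input includes a tree decomposition of width t of the primal graph, and n is the total input size. Dynamic programming takes time $|D|^t n^{O(1)}$. We determine the best possible base for every Γ.

### Previous results

The dichotomy between polynomial time and #P-hardness is due to Dyer and Greenhill [5] for graph homomorphisms, to Bulatov [6] and Dyer and Richerby [7] for relations, and to Cai and Chen [8] for complex weights. Liu and Meng [9] recently proved that the Cai–Chen criterion is decidable. These results do not distinguish among the hard cases.

The study of optimal bases began with Lokshtanov, Marx and Saurabh [10]. The closest classifications are the following.

- Focke, Marx and Rzążewski [2] treat counting *list* homomorphisms. Here Γ consists of one symmetric binary relation and all unary relations.
- Esmer, Focke, Marx and Rzążewski [1] treat list homomorphism with deletions. Greilhuber, Marx, Osipov, Piecyk, Rzążewski and Živný [3] extend the edge-deletion result to finite-valued optimization CSPs, again with lists.
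- Okrasa and Rzążewski [4] treat the graph homomorphism decision problem without lists, assuming two conjectures in algebraic graph theory.

To my knowledge, no such classification was known for counting without lists, even for a single undirected graph.

### New results

Write $A\preceq B$ if there is a polynomial-time Turing reduction from A to B that increases the width of the given decomposition by O(1) and turns path decompositions into path decompositions.

The *tw-SETH* says that 3-SAT has no $(2-\varepsilon)^t n^{O(1)}$ algorithm for any ε>0. The *pw-SETH* says the same for path decompositions [11, 12].

**Theorem 1.** There is an integer $q=q(\Gamma)\in\{1,\dots,|D|\}$, computable from Γ, with the following properties.

- **(a)** #CSP(Γ) can be solved in time $q^t n^{O(1)}$.
- **(b)** #CSP(Δ) ⪯ #CSP(Γ) for every finite set Δ of relations on a q-element domain.
- **(c)** If $q\ge2$, then #CSP(Γ) has no $(q-\varepsilon)^t n^{O(1)}$ algorithm for any ε>0, unless the tw-SETH fails. Under the pw-SETH this holds even for path decompositions.

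Distinguishing q=1 from q≥2 recovers the known decidable dichotomy [8, 9], which our proof does not use.

For graphs the base is explicit. Let H be a connected graph with at least one edge, with loops allowed.

- If H is not bipartite, a *factorization* is an isomorphism with a direct product $H_1\times\dots\times H_s$. Let $\operatorname{irr}(H_i)$ be the number of distinct neighbourhoods in $H_i$.
- If H is bipartite, the factors are graphs with designated left and right sides, and the product multiplies each side separately. Let $\operatorname{irr}(H_i)$ be the larger of the numbers of distinct neighbourhoods on the two sides.

Let p(H) be the minimum of $\max_i\operatorname{irr}(H_i)$ over all factorizations. For general H, take the maximum over components, with value 1 for an isolated vertex.

Let #Hom(H) be the problem of counting homomorphisms from a simple graph to H. Let $\#\mathrm{CSP}_p$ be the counting CSP with all ternary relations on a p-element domain.

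**Theorem 2.** For every graph H,
$$\#\mathrm{Hom}(H)\preceq\#\mathrm{CSP}_{p(H)}\preceq\#\mathrm{Hom}(H).$$
Hence p(H) is the optimal base for #Hom(H), in the sense of Theorem 1.

Recent preprints report refutations of ETH, and hence of SETH. The tw-SETH and pw-SETH follow from the weaker hypothesis for unbounded clause size, which those preprints do not refute; see [3]. Theorem 1(a), Theorem 1(b) and the reductions in Theorem 2 are unconditional.

### Method

The key idea comes from [1], and is related to the forcers of [2]. One realizes all relations on a single hard pair of values, *moves* information to that pair, and combines the moves into *indicators* that identify the value of a variable. In [1], the impossibility of a move yields a decomposition of the target graph, and hence an algorithm.

We apply this idea to the relations that arise during dynamic programming. An indicator can distinguish at most q values of one variable. It follows that each hard pair can distinguish at most $q^k$ states of k variables. We show that a constant number of tables of this size per coordinate suffices for exact computation, even with cancellation.

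We also use interpolation as in [5], Lovász's gadget algebras [13], Gram matrices as in [14], and row types as in [8]. Our data structure is inspired by Sims's sifting for permutation groups and by compact representations of Mal'tsev relations [7, 15]. Our relations need not be Mal'tsev.

## 2. The parameter and the lower bound

Let $\mathcal C$ be the smallest set of functions $D^k\to\overline{\mathbb Q}$, $k\ge0$, that contains Γ, all constants, the indicator of equality and the indicators $\delta_a$ of single elements, and is closed under three operations.

- **(G) Gadgets.** Apply functions to tuples of variables, multiply, and sum over some of the variables.
- **(H) Homomorphisms.** Replace f by $\chi\circ f$. Here χ is a homomorphism into $\overline{\mathbb Q}^*$ from a multiplicative group containing the nonzero values of f, and $\chi(0)=0$.
- **(M) Maxima.** If $f\ne0$ has nonnegative real values, replace it by the indicator of $\operatorname{argmax}f$.

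A relation is *definable* if its indicator is in $\mathcal C$. By (H), we may take supports, and reciprocals on supports. So definable relations are closed under intersection, product, projection and fixing coordinates.

A function specified on a set is extended by zero. A *weight function* is a member of $\mathcal C$ with nonnegative rational values.

**Definition.** A surjection $\pi:X\to Q$ from a nonempty definable relation is *free* if the coordinatewise preimage of every relation on Q is definable. Let **q(Γ)** be the maximum of |Q| over all free maps with $X\subseteq D$.

Constant maps are free, so $q\ge1$.

**Lemma 1.** For every finite $\Delta\subseteq\mathcal C$, we have #CSP(Δ) ⪯ #CSP(Γ).

*Proof.* We eliminate the functions of a finite derivation of Δ in reverse order. All arithmetic takes place in a fixed number field.

For (G), substitute the gadget. Its scope lies in some bag. Duplicate that bag and add the internal variables to the copy.

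For (H) and (M), suppose the new function occurs m times. Replace each occurrence by j parallel copies of f. The resulting value is $\sum_\mu c_\mu\mu^j$, where μ ranges over the polynomially many distinct products of m nonzero values of f. A Vandermonde system gives the $c_\mu$. The desired value is $\sum_\mu c_\mu\chi(\mu)$ for (H), and $c_{(\max f)^m}$ for (M).

Constants are factored out and equality constraints are contracted. It remains to remove the $\delta_a$. If a variable is pinned to two different values, return 0. Otherwise replace all variables pinned to a by one variable $z_a$, and put every $z_a$ in every bag. The instance becomes a Γ-gadget g(z) with $z\in D^D$, and we want $g(\mathrm{id})$.

Call z *similar* to id if every Γ-gadget takes the same value at both. For each dissimilar z choose a separating gadget $g_z$. The function
$$\prod_{z\text{ dissimilar}}\frac{g_z-g_z(z)}{g_z(\mathrm{id})-g_z(z)}$$
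is the indicator of the $N\ge1$ similar tuples. It expands into a fixed linear combination $\sum_i c_ih_i$ of Γ-gadgets. Thus
$$N g(\mathrm{id})=\sum_i c_i\sum_z h_i(z)g(z).$$
Each inner sum is a Γ-instance of width t+O(1). ∎

**Lemma 2.** Let $\pi:X\to Q$ be free. Then every nonnegative rational function of $\pi(x_1),\dots,\pi(x_k)$ is in $\mathcal C$.

*Proof.* The fibre size $\sum_y[\pi(x)=\pi(y)]$ is in $\mathcal C$. Dividing by it turns a sum over X into a sum over Q.

The case |Q|=1 is trivial, so take distinct $0,1\in Q$. Let T be a relation on Q. The number of $c\in\{0,1\}$ such that c=0 or $(\pi(x_1),\dots,\pi(x_k))\in T$ is $2^{1_T}$. By (H), we may replace 2 by any positive rational. Products of such functions and of indicators give the claim. ∎

**Proof of Theorem 1(b) and (c).** Take a free map with $X\subseteq D$ and |Q|=q. Replace each relation in Δ by its preimage, and weight each variable by the reciprocal of its fibre size. This preserves the count and the primal graph. Lemma 1 now gives (b).

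For q=2, apply (b) to 3-SAT. For $q\ge3$, apply it to q-Colouring. Lampis [11, 12] proved that a $(q-\varepsilon)^t n^{O(1)}$ algorithm for q-Colouring refutes the tw-SETH, and that such an algorithm for path decompositions refutes the pw-SETH. ∎

**Example.** On $\mathbb Z_4$, let Γ consist of $x+y+z=0$ and all ternary relations on parities. Both the parity map and the identity on {0,2} are free, so both binary digits can carry hard constraints.

Nevertheless q=2. By induction, every $f\in\mathcal C$ satisfies $f(2y-x)=f(x)$ whenever $f(y)\ne0$. So no three-element subset of $\mathbb Z_4$ is definable, whereas a free map with $|Q|\ge3$ would give one.

## 3. Bits and indicators

A *bit* is a pair $\beta=(B_0,B_1)$ of disjoint nonempty subsets of some $D^m$ such that the map $B=B_0\cup B_1\to\{0,1\}$ is free. We write this map as $b\mapsto\bar b$.

Two bits are *linked* if the relation $\bar b=\bar b'$ between them is definable. This is an equivalence relation, and it is our version of the moves in [1].

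**Lemma 3.**

- **(a)** Let $B_0,B_1\subseteq D^m$ be disjoint and nonempty. If the function $\lambda^{\bar a\bar b}$ on $B\times B$ is in $\mathcal C$ for a positive rational $\lambda\ne1$, then $(B_0,B_1)$ is a bit.
- **(b)** Every bit is linked to a bit with m=1.

*Proof.* (a) Products, diagonals and reciprocals give $\lambda^{\pm(\bar a+\bar b+\bar c-1)^2}$. By (M), the 1-in-3 relation is definable. It defines every Boolean relation by conjunction and existential quantification [16].

(b) Let u be a longest common prefix of a tuple in $B_0$ and a tuple in $B_1$. Let $S_i$ be the set of values that follow u in tuples of $B_i$. These two sets are nonempty and disjoint. The relation $s\in S_{\bar b}$ is defined by "some $y\in B$ begins with us and has $\bar y=\bar b$". So $(S_0,S_1)$ is a bit linked to β. ∎

Let X be definable. A subset $Y\subseteq X$ is *β-readable in X* if
$$\{(x,b)\in X\times B:\ \bar b=1_Y(x)\}$$
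is definable. The readable sets are definable and form a Boolean algebra. Its atoms are the *β-classes of X*.

Linked bits have the same classes. If $X'\subseteq X$ is definable, then each β-class of X′ lies in a β-class of X.

A *probe* is either a bit with m=1 or the symbol ⊥, for which X is a single class. There are only finitely many probes.

**Lemma 4 (indicators).** Let X be nonempty and definable.

- **(a)** For every probe β, the map from X to its β-classes is free. In particular, if $X\subseteq D$ there are at most q classes.
- **(b)** Let β be a bit, and let F be a weight function on $X\times B$ with positive row sums. Then
$$r(x)=\frac{\sum_{b\in B_1}F(x,b)}{\sum_{b\in B}F(x,b)}$$
is constant on each β-class of X.

*Proof.* (a) This is trivial for ⊥. For a bit, read membership in each class into a separate bit variable. Impose the required Boolean relation on these variables and project them away.

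(b) Call a positive rational function h on X *admissible* if the function $h(x)^{\bar b}$ on $X\times B$ is in $\mathcal C$. The function 1+r is admissible, because
$$(1+r(x))^{\bar b}=\frac{\sum_cF(x,c)\,2^{\bar b\bar c}}{\sum_cF(x,c)}.$$

Let h be admissible and put $Y=\operatorname{argmax}h$. The argmax of $(h(x)/\max h)^{\bar c}$ is the relation "$\bar c=0$ or $x\in Y$". Sum its indicator over the Boolean values $\bar c\le\bar b$, normalizing as in Lemma 2. This gives $2^{1_Y(x)\bar b}$.

Fixing b gives $2^{1_Y(x)}$. Hence $2^{-(1_Y(x)-\bar b)^2}$ is in $\mathcal C$, and its argmax shows that Y is readable.

Moreover, $h\cdot2^{-N1_Y}$ is admissible. For large N its argmax is the next level set of h. By iteration, every level set of 1+r is readable. ∎

The algorithm rests on the next three consequences. The *row* of x in a relation G is $\{y:(x,y)\in G\}$.

**Lemma 5 (nested rows).** For all $\emptyset\ne V_0\subsetneq V_1\subseteq D^m$ there is a probe β with the following property. If X and $G\subseteq X\times V_1$ are definable, and the row of each $x\in X$ is $V_0$ or $V_1$, then the row is constant on each β-class of X.

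*Proof.* If $(V_0,V_1\setminus V_0)$ is a bit, take a probe linked to it and apply Lemma 4(b) to $1_G$.

Otherwise take ⊥. We claim that only one row occurs. If both occurred, then $\sum_x1_G(x,a)1_G(x,b)$ would equal |X| on $V_0^2$, and a smaller positive constant on the rest of $V_1^2$. By Lemma 3(a), the pair would be a bit. ∎

**Lemma 6 (changing a coordinate).** Let Y be definable, let S be its projection to coordinate j, and let β be a probe. Suppose $y\in Y$, and s lies in the β-class of $y_j$ in S. Then the β-class of y in Y contains a tuple with j-th coordinate s.

*Proof.* This is trivial for ⊥. Otherwise let $Y_0$ be the class of y. Apply Lemma 4(b) on $S\times B$ to
$$F(a,b)=|\{z\in Y:\ z_j=a,\ 1_{Y_0}(z)=\bar b\}|.$$
Here $r(a)>0$ exactly when a is the j-th coordinate of a tuple in $Y_0$. ∎

Call a pair $a,a'\in D^m$ *β-good* if the following holds. For every definable X and every weight function F positive on $X\times\{a,a'\}$, the ratio $F(x,a')/F(x,a)$ is constant on each β-class of X. A pair is *good* if it is β-good for some probe.

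**Lemma 7 (connectivity).** For every nonempty definable $S\subseteq D^m$, the graph of good pairs on S is connected.

*Proof.* Take a counterexample S of minimum size. Then:

(∗) A definable subset of S that meets two components equals S.

Choose a,a′ in different components. By (∗), a weight function positive on $X\times\{a,a'\}$ is positive on $X\times S$. The pair is not ⊥-good, so some such F has non-proportional columns a and a′. On $S\times S$ put
$$M(s,s')=\sum_{x\in X}F(x,s)F(x,s'),\qquad \kappa(s,s')=\frac{M(s,s')^2}{M(s,s)M(s',s')}.$$
By Cauchy–Schwarz, $0<\kappa\le1$, with equality exactly for proportional columns.

Apply (H) with $\chi(\ell)=2^{\lfloor N\log\ell\rfloor}$ for each prime ℓ, where N is large. This turns κ into a function $2^{-d}\in\mathcal C$. Here d is symmetric, nonnegative and integer-valued, and it vanishes exactly for proportional columns. It depends only on the proportionality classes.

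Each proportionality class $[s]=\operatorname{argmin}d(s,\cdot)$ is a proper definable subset of S. So it lies in one component.

Take s,s′ in different components. For rational $\tau\in[0,1]$, the set
$$A_\tau=\operatorname{argmin}_{y\in S}\big((1-\tau)d(s,y)+\tau d(s',y)\big)$$
is definable. We have $A_0=[s]$ and $A_1=[s']$. The minimum is piecewise linear in τ with rational breakpoints, and the sets $A_\tau$ at the two ends of each piece intersect. Hence some $A_\tau$ meets two components, and so equals S.

Comparing y=s with y=s′ gives τ=1/2. Therefore
$$d(s,y)+d(s',y)=d(s,s')\qquad\text{for all }y\in S.$$
Suppose s″ also lies outside the component of s. Use this identity for (s,s′) at y=s″ and for (s,s″) at y=s′. Adding the two equations gives $d(s',s'')=0$.

So there are exactly two components $B_0,B_1$, and each is a proportionality class. Let c>0 be the value of d between them, and fix $b_0\in B_0$. Then
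$$d(y,b_0)+d(b_0,z)-d(y,z)=2c\,\bar y\bar z.$$
By Lemma 3(a), $(B_0,B_1)$ is a bit.

Finally, let X′ be definable and let F′ be any weight function positive on $X'\times\{a,a'\}$, and hence on $X'\times S$. Fix $x\in X'$. Rescale $F'(x,\cdot)$ on $B_1$ so that its maxima on $B_0$ and $B_1$ agree. By (∗), the argmax is S. Thus $F'(x,\cdot)$ is constant on each $B_i$.

The ratio $F'(x,a')/F'(x,a)$ is therefore determined by the quantity r(x) of Lemma 4(b). By Lemmas 4(b) and 3(b), the pair a,a′ is good. This is a contradiction. ∎

## 4. A data structure for definable relations

We use a random-access machine. All constants and exponents of polynomials depend only on Γ.

For $Z\subseteq D^k$, let ⟨Z⟩ be the smallest definable relation containing Z. If |Z|=O(1), then ⟨Z⟩ has constant size, and we can compute it and its β-classes in time poly(k). Indeed, coordinates that agree throughout Z agree throughout ⟨Z⟩. Deleting duplicate coordinates is a definable bijection that leaves at most $|D|^{|Z|}$ coordinates. So a fixed finite table suffices.

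For each definable $S\subseteq D$ and each probe β, fix a set $\operatorname{rep}_\beta(S)$ of representatives of the β-classes. By Lemma 4(a), it has at most q elements.

An *extension query* for $R\subseteq D^k$ takes a word $u\in D^j$. It returns a tuple of R beginning with u, or reports that none exists. Let $N_R(u)$ be the set of values a such that ua has an extension.

- R is *searchable at cost P* if queries of length j can be answered in time $q^{k-j}P$.
- An *index* for R is a data structure that answers all queries in time bounded by a fixed polynomial in k.

We always assume $P\ge k+1$.

A *labelling* of a definable $X\subseteq D^k$ assigns a nonempty set $L(x)\subseteq\Lambda$ to each $x\in X$, where |Λ|=O(1). It is *definable* if the labels can be identified with disjoint nonempty subsets of some $D^m$ so that $\{(x,y):x\in X,\ y\in\bigcup L(x)\}$ is definable. We identify a set of labels with its union. The arity m need not be bounded.

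For a prefix u, let L(u) be the union of L(x) over all extensions $x\in X$ of u.

**Lemma 8 (finding labels).** Let L be a definable labelling of X. Suppose extension queries for X and evaluations of L on full tuples take time P. Then for $u\in D^j$ we can compute L(u), with a witnessing extension for each label, in time $q^{k-j}P\operatorname{poly}(k)$.

In particular, the set of tuples carrying a given label is searchable at cost $P\operatorname{poly}(k)$.

*Proof.* We construct procedures $A_d(u)$ that return $\min(d,|L(u)|)$ distinct labels with witnesses. The procedure $A_1$ needs one query and one evaluation.

The procedure $A_{d+1}(u)$ first computes $V_0=A_d(u)$. If $|V_0|<d$, it returns $V_0$. Otherwise, for each probe β, it runs the following search from w=u. It stops as soon as it sees a label outside $V_0$, and returns that label together with $V_0$.

- If |w|=k, evaluate L(w).
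- If |w|<k, run $A_d(ws)$ for all $s\in D$. If no new label appears, these calls identify the definable set $S=\{s:V_0\subseteq L(ws)\}$. Recurse on ws for each $s\in\operatorname{rep}_\beta(S)$.

If no search finds a new label, it returns $V_0$.

For correctness, suppose $L(u)\ne V_0$. Let $V_1$ be a minimal definable set of labels with $V_0\subsetneq V_1\subseteq L(u)$. Take the probe β that Lemma 5 gives for $(V_0,V_1)$.

Consider a search node w with |w|<k and $V_1\subseteq L(w)$ at which no new label appears. Some L(ws) meets $V_1\setminus V_0$. This s lies in S, since otherwise $A_d(ws)$ would have exposed a new label.

By minimality, $L(ws')\cap V_1$ equals $V_0$ or $V_1$ for every $s'\in S$. By Lemma 5, the representative $s^*$ of s satisfies $V_1\subseteq L(ws^*)$. So the search continues at a node with the same property. It finds a new label at length k at the latest.

Let $T_d(l)$ be the running time when l coordinates remain. Then
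$$T_{d+1}(l)\le T_d(l)+O\Big(q^lP+\sum_{i<l}q^iT_d(l-i-1)\Big).$$
By induction, $T_d(l)=O(q^l(l+1)^{d-1}P)$. Take d=|Λ|. ∎

The *β-tree* of a nonempty definable $X\subseteq D^k$ has the empty word as its root. The children of a node u of length less than k are the words us with $s\in\operatorname{rep}_\beta(N_X(u))$. At u we store one extension of us for **every** $s\in N_X(u)$.

There are at most $q^j$ nodes at depth j. So if X is searchable at cost P, the tree can be built in time $q^kP\operatorname{poly}(k)$.

**Lemma 9 (sifting).** Given the β-tree and $x\in X$, we can compute in time poly(k) tuples $x=x^0,\dots,x^k\in X$ with the following properties.

- The first j coordinates of $x^j$ form a node.
- Let $Z_j$ be the set stored at the node formed by the first j−1 coordinates of $x^{j-1}$. Then $x^{j-1}$ and $x^j$ lie in the same β-class of $Y_j=\langle\{x^{j-1}\}\cup Z_j\rangle$.

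In particular, $x^k$ is a leaf in the same β-class of X as x.

*Proof.* Let u be the node where $Z_j$ is stored. We have $Y_j\subseteq X$, all tuples of $Y_j$ begin with u, and the projection of $Y_j$ to coordinate j is $N_X(u)$. Lemma 6 supplies $x^j$. We find it by table lookup, since $Y_j$ has at most |D|+1 generators. ∎

**Lemma 10 (indexing).** If a definable $R\subseteq D^k$ is searchable at cost P, then an index for R can be built in time $q^kP\operatorname{poly}(k)$.

*Proof.* Assume R is nonempty, and store one of its tuples. A *witness* for a word is a tuple of R beginning with that word.

For $i=0,\dots,k-1$ we build a procedure $\mathrm{Step}_i$. Given a witness for $u\in D^i$, it returns a witness for ua for every $a\in N_R(u)$. Successive steps answer any extension query.

*Preprocessing for $\mathrm{Step}_i$.* Let X be the projection of R to its first i coordinates. The earlier steps answer extension queries for X. For nonempty $V\subseteq D$, put
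$$X_V=\{w\in X:V\subseteq N_R(w)\}.$$
This relation is definable.

The labelling $L(w)=N_R(w)^{|D|}$ of X is definable and can be evaluated in time $O(q^{k-i}P)$. The relation $X_V$ consists of the tuples carrying a fixed label that lists V. By Lemma 8, it is searchable at cost $q^{k-i}P\operatorname{poly}(k)$.

Build the β-trees of all nonempty $X_V$ for all probes. For each leaf or stored tuple z, and each $a\in N_R(z)$, store a witness for za. The total time is $q^kP\operatorname{poly}(k)$.

*The procedure.* Maintain a nonempty $V\subseteq N_R(u)$ and witnesses for $\{u\}\times V$. The input witness supplies the first value. For each probe β, do the following.

1. Sift u in the β-tree of $X_V$. This gives $u^0,\dots,u^i$ and the sets $Z_j$ and $Y_j$.
2. For $j=1,\dots,i$, let $W_j$ consist of the known witnesses for $(\{u^{j-1}\}\cup Z_j)\times V$. Find witnesses for $\{u^j\}\times V$ in $\langle W_j\rangle$.
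3. Retrieve all stored witnesses for the leaf $u^i$. For $j=i,\dots,1$, add the witnesses held for $u^j$ to $W_j$, obtaining $W'_j$. For every a, keep one witness for $u^{j-1}a$ from $\langle W'_j\rangle$, if there is one.

If this finds a new value after u, enlarge V and repeat. Stop when no probe finds a new value.

Step 2 is possible for the following reason. The set of words w such that $\langle W_j\rangle$ contains a witness for every wa with $a\in V$ is definable. It contains the generators of $Y_j$, so it contains $Y_j$.

All tuples produced lie in R. All generating sets have constant size. The procedure uses only stored data, so its running time is a fixed polynomial in k.

*Completeness.* Suppose $V\ne N_R(u)$. Choose a minimal definable $V_1$ with $V\subsetneq V_1\subseteq N_R(u)$. Let β be the probe from Lemma 5 for $(V,V_1)$.

Apply that lemma to the rows $N_R(w)\cap V_1$ for $w\in X_V$. It gives $V_1\subseteq N_R(u^i)$. So step 3 starts with witnesses for $\{u^i\}\times V_1$.

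Suppose it holds witnesses for $\{u^j\}\times V_1$. Project $\langle W'_j\rangle$ to the first i+1 coordinates and intersect with $Y_j\times V_1$. Every row of this relation is definable and contains V, so it equals V or $V_1$. The row of $u^j$ is $V_1$.

Since $u^{j-1}$ and $u^j$ share a β-class **of $Y_j$**, Lemma 5 shows that the row of $u^{j-1}$ is also $V_1$. By downward induction, the procedure finds witnesses for $\{u\}\times V_1$. ∎

**Lemma 11 (intersection).** From indexes for definable $R_1,R_2\subseteq D^k$, an index for $R_1\cap R_2$ can be built in time $q^k\operatorname{poly}(k)$.

*Proof.* Let $I_i$ be the intersection of the projections of $R_1$ and $R_2$ to the first i coordinates. An index for $I_0$ is trivial. Given an index for $I_i$, put
$$X=\{ua:\ u\in I_i,\ a\in N_{R_1}(u)\},\qquad L(ua)=\{a\}\times N_{R_2}(u).$$
This is a definable labelling, and queries and evaluations take time poly(k).

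The relation $I_{i+1}$ consists of the tuples with a label of the form (c,c). Lemmas 8 and 10 give an index for it. Finally, $I_k=R_1\cap R_2$. ∎

## 5. The counting algorithm

Let K be a number field containing the values of Γ. We need a homomorphism ψ from $K^*$ to a finite group of complex roots of unity. It must be computable in polynomial time and injective on the roots of unity of K.

Write $K=\mathbb Q(\theta)$ with θ an algebraic integer. Choose an odd prime ℓ modulo which the minimal polynomial of θ has a simple root; infinitely many such primes exist. Hensel's lemma embeds K in $\mathbb Q_\ell$. Let ψ(x) be the leading ℓ-adic digit of x, with $\mathbb F_\ell^*$ identified with the complex (ℓ−1)-th roots of unity.

Distinct roots of unity in $\mathbb Q_\ell$ have distinct leading digits. After clearing denominators, the valuation of x is at most that of its norm. So Hensel lifting to polynomial precision computes ψ(x).

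The quotient of $K^*$ by its roots of unity is free abelian, by the unit theorem and unique factorization of ideals. Consequently:

(†) If $\psi(\omega)=1$, and $\chi(\omega)=1$ for every homomorphism $\chi:K^*\to\mathbb Q_{>0}$, then ω=1.

**Lemma 12 (summation).** Let $F\in\mathcal C$ have arity $k+1\le n$ and values in K of bit size $n^{O(1)}$. Put $G(u)=\sum_aF(u,a)$. Suppose we have an index for supp F and can evaluate F in time P. Then in time $q^kPn^{O(1)}$ we can build:

1. tables that evaluate G using at most **one** evaluation of F and $n^{O(1)}$ further time;
2. an index for supp G.

*Proof.* Let X be the projection of supp F to its first k coordinates. The *type* of $u\in X$ is the vector $\psi(F(u,\cdot))$ up to a scalar. There are O(1) types.

Having the same type is a definable relation. Indeed, put
$$M(u,u')=\sum_a\psi(F(u,a))\,\overline{\psi(F(u',a))}.$$
This is in $\mathcal C$, because conjugation inverts roots of unity. By Cauchy–Schwarz, the same-type relation is the argmax on $X^2$ of
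$$\frac{M(u,u')M(u',u)}{M(u,u)M(u',u')}.$$

So the types form a definable labelling of X, and each type class U is definable. By Lemmas 8 and 10, build an index and all β-trees for each U. Store the row $F(z,\cdot)$ at every leaf z.

The rows in U have a common definable support $S_U\subseteq D$. For $u,u'\in U$ and $a,a'\in S_U$, the cross ratio
$$\omega=\frac{F(u,a)F(u',a')}{F(u,a')F(u',a)}$$
satisfies ψ(ω)=1. Apply the definition of a good pair to the weight functions $\chi\circ F$, and use (†). This gives ω=1 in each of the following cases.

- **(A)** The pair a,a′ is β-good, and u,u′ share a β-class of U.
- **(B)** The pair u,u′ is β-good, and a,a′ share a β-class of a definable $S\subseteq S_U$.

*Evaluation.* Use the indexes to find the type class U containing u. If there is none, return 0.

For each β-good pair a,a′ in $S_U$, sift u in the β-tree of U. By (A), the row stored at the leaf gives $F(u,a')/F(u,a)$. By Lemma 7, these ratios determine the row $F(u,\cdot)$ up to a scalar. One evaluation of F fixes the scalar, and we sum the row.

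*Support.* Fix U. For nonempty definable $S\subseteq S_U$, put
$$g_S(u)=\sum_{a\in S}F(u,a),\qquad R_S=\{u\in U:g_S(u)\ne0\}.$$
We index the definable relations $R_S$ by induction on |S|.

Suppose first that $S=B_0\cup B_1$ for some bit $(B_0,B_1)$. Then $R_S\subseteq R_{B_0}\cup R_{B_1}$. For $i\in\{0,1\}$, give each $u\in R_{B_i}$ the label $B_i$. Also give it the label $B_{1-i}$ if $g_S(u)\ne0$.

This labelling is definable, because its relation is the support on $R_{B_i}\times S$ of
$$(u,b)\longmapsto\sum_{a\in S}F(u,a)\,[\bar a=i\text{ or }\bar b\ne i].$$
By Lemma 8, both sets $R_S\cap R_{B_i}$ are searchable at cost $Pn^{O(1)}$. Lemma 10 gives an index for their union $R_S$.

Now suppose that S is not the union of the two parts of a bit. Then every probe has a single class on S, since a proper nonempty readable subset and its complement would form a bit. By (B) and Lemma 7 applied to U, all rows $F(u,\cdot)|_S$ with $u\in U$ are nonzero multiples of each other. Hence $R_S$ is empty or equals U. Testing one tuple decides which.

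Finally, supp G is the union of the sets $R_{S_U}$ over the O(1) types. Apply Lemma 10 once more. ∎

**Proof of Theorem 1(a).** Convert the decomposition to a nice one of polynomial size, with empty root and leaf bags and one node introducing each constraint. Order the variables by increasing distance of their forget nodes from the root. Then a forgotten variable is always last in the child's bag.

At a node τ, let $F_\tau$ be the usual dynamic programming function. It is the product of the constraints introduced in the subtree, summed over the variables forgotten there. It lies in $\mathcal C$ and has arity at most t+1. Its values lie in K and have polynomial bit size.

Working upwards, we build an index for $\operatorname{supp}F_\tau$ and a procedure that evaluates $F_\tau$.

- At a leaf, $F_\tau=1$.
- Introducing a variable adds an unconstrained coordinate. Lemma 10 gives the new index.
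- Introducing a constraint, or joining two children, multiplies two functions. Their supports intersect, so Lemma 11 applies. A single constraint, viewed as a relation on the bag, is trivial to index.
- Forgetting a variable is Lemma 12.

An evaluation at τ calls the procedure of each child at most once. Its additional work is bounded by one fixed polynomial in n. Hence every evaluation takes time $n^{O(1)}$, regardless of the depth of τ.

Each node is therefore processed in time $q^{t+1}n^{O(1)}$. Evaluating at the root gives the answer. ∎

## 6. Computing q(Γ)

Ternary relations on a finite set define all relations on it by conjunction and existential quantification. So freeness of a map amounts to finitely many definability tests. It suffices to prove that definability is decidable. This also makes all the fixed tables used above computable.

A *basic function* is a scalar multiple of a gadget over Γ, equality and the $\delta_a$. An *identity* is a homogeneous polynomial over $\overline{\mathbb Q}$, in the entries of a k-ary function, that vanishes on all basic k-ary functions.

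**Lemma 13.** A nonempty relation R is definable if and only if $1_R$ satisfies every identity.

*Proof.* The functions satisfying all identities form the Zariski closure of the basic functions. This family is closed under (G), since a gadget is a polynomial map that takes basic functions to basic functions. In particular, if it contains f, then it contains all pointwise powers $f^j$ with $j\ge1$.

For an identity Π, write $\Pi(f^j)=\sum_\mu c_\mu\mu^j$, grouping the monomials by their nonzero values μ at f. Then every $c_\mu$ is zero. As in Lemma 1, Π vanishes on the results of applying (H) or (M) to f. So every member of $\mathcal C$ satisfies every identity.

Conversely, suppose R is not definable. For each support T of a basic function, we find a homogeneous polynomial that vanishes on all basic functions with support T, but not on $1_R$. The product of these polynomials is an identity that $1_R$ violates.

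If $R\not\subseteq T$, take the entry at a tuple of $R\setminus T$.

Otherwise let $W\subseteq\mathbb Q^T$ be spanned by the constant vectors and the vectors $v\circ f$. Here f ranges over K-valued basic functions with support T, and $v:K^*\to\mathbb Z$ ranges over homomorphisms. For each $w\in W$, the function $2^{-Nw}$ on T is in $\mathcal C$ for some positive integer N. By (M), no $w\in W$ is zero on R and positive on $T\setminus R$.

Farkas' lemma gives an integer vector $\nu\perp W$ that is nonnegative and not identically zero on $T\setminus R$. For each f as above, $\prod_xf(x)^{\nu_x}$ is a root of unity in K. Multiply ν by the number of such roots, so that this product is always 1. Then
$$\prod_{\nu_x>0}f(x)^{\nu_x}-\prod_{\nu_x<0}f(x)^{-\nu_x}$$
is homogeneous and vanishes on all basic functions with support T. It equals −1 at $1_R$. ∎

We can decide whether a given homogeneous polynomial Π of degree d is an identity, using tensor powers in the spirit of [7, 13]. The value Π(f) is a linear functional of $f^{\otimes d}$. This tensor power is computed by the same gadget over the domain $\Omega=D^d$, with each constraint replaced by its d-th tensor power. So it suffices to bound the size of the gadgets needed to span all k-ary gadget functions over Ω.

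Split the sum over the internal variables according to their pattern of equalities. Patterns with more than |Ω| blocks contribute zero. By Möbius inversion, each remaining term is a linear combination of gadgets with $l\le|\Omega|$ internal variables.

On k+l variables, the spans of products of at most j constraints form an increasing chain in a space of dimension $|\Omega|^{k+l}$. Once two consecutive spans agree, the chain is constant. So $|\Omega|^{k+l}$ constraints suffice.

By Lemma 13, the non-definable relations can therefore be enumerated. The set $\mathcal C$ can also be enumerated, because the lattice of multiplicative relations among finitely many algebraic numbers is computable [17]. Running both enumerations decides definability. This completes the proof of Theorem 1. ∎

## 7. Graph homomorphisms

**Lemma 14 (independence).** Let $\beta_1,\dots,\beta_s$ consist of ⊥ and pairwise unlinked bits. Let $\pi_i$ be a partition of a nonempty definable X into unions of $\beta_i$-classes. Under the uniform distribution on X, the partitions $\pi_i$ are mutually independent.

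*Proof.* The partition for ⊥ is trivial. Let Y and Y′ be readable by unlinked bits β and β′. Put
$$F(b,b')=|\{x\in X:\ 1_Y(x)=\bar b,\ 1_{Y'}(x)=\bar b'\}|.$$
Suppose Y and Y′ are dependent. Then the ratio in Lemma 4(b), taken for the bit β′, has one value on $B_0$ and a different value on $B_1$. So $B_1$ is β′-readable in B, and the bits are linked. This contradiction proves pairwise independence.

Now condition on a part of $\pi_1$, which is definable. By induction on the number of partitions, the others are mutually independent on that part. By pairwise independence, their marginals are unchanged. ∎

**Proof of Theorem 2.** Write p=p(H).

*The first reduction.* Treat the components of the input graph separately. For a connected input, sum over the components of H, and over the two assignments of sides in the bipartite case.

Homomorphism counts multiply over the factors of a factorization. In each factor of an optimal factorization, merge vertices with equal neighbourhoods and record their multiplicities as unary weights. This gives counting CSPs with nonnegative integer weights on at most p values, with the same primal graph. By Lemmas 1 and 2, they reduce to $\#\mathrm{CSP}_p$.

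*The second reduction.* Let Γ consist of the edge relation of H. Instances of #CSP(Γ) are graphs that may have loops. Replace every loop by a cycle of length j through its vertex.

By diagonalizing the adjacency matrix of H, the count has the form $\sum_\mu c_\mu\mu^j$, with polynomially many known nonzero μ. The values for $j\ge3$ determine the value for j=1, which is the original count. So #CSP(Γ) ⪯ #Hom(H). By Theorem 1(b), it remains to prove $p\le q(\Gamma)$.

Consider a component with at least one edge. If it is bipartite, let $V_L,V_R$ be its sides. Otherwise let both be its vertex set. These sets are definable, as the sets of endpoints of walks of suitable fixed lengths from a pinned vertex. Let $E\subseteq V_L\times V_R$ be the edge relation and A its matrix.

Let $\beta_1,\dots,\beta_s$ consist of ⊥ and one probe from each linkage class. Let $\pi_i$ map the vertices of each side to their $\beta_i$-classes in that side.

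For large N, the weight function $(AA^{\mathsf T})^NA$ is positive on $V_L\times V_R$. Suppose $x,x'\in V_L$ have $\pi_i(x)=\pi_i(x')$ for all i. By Lemma 7 applied to $V_R$, their rows in this matrix are proportional. The matrix has the same left kernel as A, so their rows in A are proportional. These are nonzero 0/1 rows, so they are equal. The same argument applies to $V_R$.

Thus adjacency depends only on the vectors of classes. Let $E_i$ be the image of E under $(x,y)\mapsto(\pi_i(x),\pi_i(y))$. By Lemma 14 applied to E, the joint map $E\to\prod_iE_i$ is onto. Hence
$$(x,y)\in E\iff(\pi_i(x),\pi_i(y))\in E_i\text{ for all }i.$$

By Lemma 14 applied to either side, the numbers of vertices with each class vector $(c_1,\dots,c_s)$ form a positive integer tensor of rank one. Such a tensor equals $\prod_iw_i(c_i)$ for positive integer vectors $w_i$, because a tensor product of primitive integer vectors is primitive.

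Let $H_i$ be the graph $E_i$ with each class c replaced by $w_i(c)$ copies. In the non-bipartite case use the same $w_i$ on both sides; each $E_i$ is then symmetric. The component is isomorphic to $\prod_iH_i$, and $\operatorname{irr}(H_i)\le q(\Gamma)$ by Lemma 4(a). Therefore $p\le q(\Gamma)$. ∎

## References

1. B. C. Esmer, J. Focke, D. Marx, P. Rzążewski. List homomorphisms by deleting edges and vertices: tight complexity bounds for bounded-treewidth graphs. ESA 2024. arXiv:2210.10677.
2. J. Focke, D. Marx, P. Rzążewski. Counting list homomorphisms from graphs of bounded treewidth: tight complexity bounds. SODA 2022. arXiv:2107.06889.
3. J. Greilhuber, D. Marx, G. Osipov, M. Piecyk, P. Rzążewski, S. Živný. Tight algorithms for conservative finite-valued CSPs parameterized by treewidth. arXiv:2611.16729.
4. K. Okrasa, P. Rzążewski. Fine-grained complexity of the graph homomorphism problem for bounded-treewidth graphs. SIAM J. Comput., 2021.
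5. M. Dyer, C. Greenhill. The complexity of counting graph homomorphisms. Random Structures & Algorithms, 2000.
6. A. Bulatov. The complexity of the counting constraint satisfaction problem. J. ACM, 2013.
7. M. Dyer, D. Richerby. An effective dichotomy for the counting constraint satisfaction problem. SIAM J. Comput., 2013.
8. J.-Y. Cai, X. Chen. Complexity of counting CSP with complex weights. J. ACM, 2017.
9. C. Liu, B. Meng. From block orthogonality to decidability in complex-weighted counting CSP. arXiv:2608.14845.
10. D. Lokshtanov, D. Marx, S. Saurabh. Known algorithms on graphs of bounded treewidth are probably optimal. ACM Trans. Algorithms, 2018.
11. M. Lampis. The primal pathwidth SETH. arXiv:2403.07239.
12. M. Lampis. k-SUM hardness implies treewidth-SETH. SODA 2026.
13. L. Lovász. The rank of connection matrices and the dimension of graph algebras. European J. Combin., 2006.
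14. A. Bulatov, M. Grohe. The complexity of partition functions. Theoret. Comput. Sci., 2005.
15. A. Bulatov, V. Dalmau. A simple algorithm for Mal'tsev constraints. SIAM J. Comput., 2006.
16. T. Schaefer. The complexity of satisfiability problems. STOC 1978.
17. D. Masser. Linear relations on algebraic groups. In *New Advances in Transcendence Theory*, 1988.
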